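\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathrm e}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\mc}{\mathcal}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\im}{Im}

\title[The mKdV equation with measures as initial data]{On the defocusing modified Korteweg--de Vries equation with measures as initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Finite measures form a scaling-critical class of initial data for the modified Korteweg--de Vries equation. We prove that the real defocusing equation is globally well posed for such data, with no restriction on their size. More precisely, the solution map extends uniquely from Schwartz functions to a map that is continuous under weak convergence of measures, and the resulting solutions are locally cube integrable and satisfy the equation in the sense of distributions. The argument treats the solution as the drift of a diffusion and starts from the Sturm--Liouville analysis behind Portenko's approximation of skew Brownian motion. It also shows that every such solution is asymptotically self-similar, with a profile that depends only on the total mass of the data.
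\end{abstract}

\maketitle

\section{Introduction}

The defocusing modified Korteweg--de Vries (mKdV) equation
\begin{equation}\label{mkdv}
u_t+u_{xxx}=6u^2u_x,\qquad u=u(t,x)\in\R,\quad (t,x)\in\R^2,
\end{equation}
came to prominence with the work of Miura \cite{miura}, and was among the first equations solved by inverse scattering \cite{akns}. It is invariant under the scaling
\begin{equation}\label{scaling}
u(t,x)\longmapsto \lambda u(\lambda^3t,\lambda x),\qquad \lambda>0,
\end{equation}
which preserves the $L^1$ norm of the data. Thus integrable functions and finite measures are critical for \eqref{mkdv}, as is the Sobolev exponent $-\frac12$.

The subcritical Cauchy problem is well understood. Kenig, Ponce and Vega \cite{kpv93} proved local well-posedness in $H^{1/4}$, and Gr\"unrock and Vega \cite{gv} in almost critical Fourier--Lebesgue spaces. Harrop-Griffiths, Killip and Vi\c san \cite{hkv} proved global well-posedness in $H^s$ for all $s>-\frac12$, a range that is optimal on the Sobolev scale; see \cite{hkvz} for modulation spaces. None of these spaces contains $L^1$, or a single Dirac mass. At the critical level, self-similar solutions have been constructed from Painlev\'e transcendents \cite{pv,dk}, and Correia, C\^ote and Vega \cite{ccv,cc} have described the flow near small self-similar solutions, including subcritical perturbations at the singular time. To our knowledge, for general data in $L^1$, even small ones, neither the existence of a solution nor the convergence of smooth approximations has been established.

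The same critical scaling occurs in probability. Let $a$ be an integrable function with integral $\alpha$, and let
\begin{equation}\label{aeps}
a_\eps(x)=\eps^{-1}a(\eps^{-1}x).
\end{equation}
By a theorem of Portenko \cite{portenko}, the diffusions generated by $\frac12f''+a_\eps f'$ converge to the skew Brownian motion with parameter $\tanh\alpha$. Bobrowski and Pilipenko \cite{bp} recently derived this from a property of the equation
\begin{equation}\label{sl}
\tfrac12f''+af'=\lambda f .
\end{equation}
An integrating factor turns \eqref{sl} into a fixed point problem that involves only the primitive of $a$, and whose contraction constant is controlled by $\|a\|_{L^1}$. The eigenfunctions therefore converge even though the drifts become singular. Now, \eqref{sl} with $a=u(t,\cdot)$ is a form of the spectral problem associated with \eqref{mkdv}.

Our aim is to use this idea to solve \eqref{mkdv} for all finite measures. In Section \ref{sec:main} we state that weak convergence of the data implies convergence of the solutions at all times (Theorem \ref{thm:1}). The proof, given in Section \ref{sec:proof}, has two parts. The argument of \cite{bp} shows that the reflection coefficients of the data converge. The flow does not preserve integrability, but it does preserve a uniform bound on these coefficients. We show that this bound gives a second family of uniform contractions, from whose fixed points the solution can be read off.

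In Section \ref{sec:weak} we prove that the limit satisfies \eqref{mkdv} in the sense of distributions, across the initial time as well (Theorem \ref{thm:2}). This needs a further argument, because at the critical regularity local smoothing just fails to control $u^3$. The missing gain comes from the fact that the fixed points, as $(t,x)$ ranges over the whole plane, form a set with small covering numbers. Finally, in Section \ref{sec:flow} we embed the finite measures in a larger scale-invariant class on which \eqref{mkdv} defines a group (Theorem \ref{thm:3}).

We close the introduction by recording our other debts. Inverse scattering for reflection coefficients that are merely bounded is developed, in the discrete setting, in \cite{vy,tt}; Lemma \ref{lem:hankel} is a Marchenko-type identity in that spirit. Hankel operators were applied to the KdV equation with singular data in \cite{grr}. Muckenhoupt weights appear in inverse spectral theory in \cite{bessonov}, and a relative of the conserved quantity \eqref{entropy} is used in \cite{bd} to bound negative Sobolev norms. Lemma \ref{lem:kato} combines Kato's smoothing argument \cite{kato} with a conservation law that depends on a spectral parameter, as is done in \cite{kv,hkv}. The two-particle operator in Lemma \ref{lem:net} is suggested by bilinear virial identities \cite{plv}, and the passage from variation bounds to space-time bounds by \cite{ck}.

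\section{Portenko-type approximation for the mKdV equation}\label{sec:main}

Let $\mc S$ be the space of real Schwartz functions on $\R$. Each $a\in\mc S$ is the initial value of a unique solution $u\in C^\infty(\R;\mc S)$ of \eqref{mkdv} (see e.g.\ \cite{kato}); we call these \emph{Schwartz solutions}. We write $\hat f(\xi)=\int\e^{-i\xi x}f(x)\ud x$, and $\|\cdot\|_p$ for the norm of $L^p(\R)$.

Let $\mc M$ be the space of finite signed Borel measures on $\R$, with the total variation norm. Integrable functions are regarded as members of $\mc M$. We write $\nu_n\Rightarrow\nu$ if $\int\varphi\ud\nu_n\to\int\varphi\ud\nu$ for all bounded continuous $\varphi$. By Prokhorov's theorem for signed measures \cite[Thm.~8.6.2]{bogachev}, such a sequence satisfies
\begin{equation}\label{tight}
M\coloneqq\sup_n\|\nu_n\|<\infty,\qquad \lim_{L\to\infty}\sup_n|\nu_n|(\R\setminus[-L,L])=0 .
\end{equation}
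By truncating and mollifying, for each $\nu\in\mc M$ we find $a_n\in\mc S$ such that $a_n\Rightarrow\nu$ and $\|a_n\|_1\le\|\nu\|$.

Here is the first of our main results.

\begin{thm}\label{thm:1}
For each $\nu\in\mc M$ there is a unique $u_\nu\in\bigcap_{s<-1/2}C(\R;H^s)$ with the following property. If $u_n$ are Schwartz solutions and $u_n(0)\Rightarrow\nu$, then
\[
\lim_{n\to\infty}u_n(t)=u_\nu(t)
\]
in $H^s$ for every $s<-\frac12$, locally uniformly in $t\in\R$. Moreover:
\begin{itemize}
\item[(a)] $u_\nu(0)=\nu$;
\item[(b)] if $\nu_n\Rightarrow\nu$ in $\mc M$, then $u_{\nu_n}\to u_\nu$ in the same sense;
\item[(c)] there is an absolute constant $C$ such that
\[
\sup_{t\in\R}\,\sup_{\ka>0}\,\frac1\ka\int_{-\ka}^\ka|\hat u_\nu(t,\xi)|^2\ud\xi\le C\|\nu\|^2 .
\]
\end{itemize}
\end{thm}

In particular, for $a\in\mc S$ the solutions that start from the functions \eqref{aeps} converge, and the limit depends on $a$ only through $\alpha$. By scaling, convergence of this kind is also a statement about large times.

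\begin{corollary}\label{cor:ss}
Let $\nu\in\mc M$ and $\alpha=\nu(\R)$. The solution $u_{\alpha\delta_0}$ is invariant under \eqref{scaling}, and
\[
\lim_{t\to\infty}t^{1/3}u_\nu(t,t^{1/3}\,\cdot\,)=u_{\alpha\delta_0}(1)\qquad\text{in }H^s,\quad s<-\tfrac12 .
\]
\end{corollary}

\begin{proof}
Let $\nu^\lambda$ be the image of $\nu$ under $x\mapsto x/\lambda$. The transformation \eqref{scaling} takes $u_\nu$ to $u_{\nu^\lambda}$: this holds for Schwartz data and is preserved in the limit. Since $\delta_0^\lambda=\delta_0$, and $\nu^\lambda\Rightarrow\alpha\delta_0$ as $\lambda\to\infty$, both claims follow.
\end{proof}

\begin{remark}\

\textbf{(a)} Well-posedness is understood as in \cite{kv,hkv}: the solution map has a unique continuous extension from $\mc S$. We do not claim uniqueness among all distributional solutions. If $\nu\in\mc M\cap H^\sigma$ with $\sigma>-\frac12$, then $u_\nu$ is the solution constructed in \cite{hkv}, because $\nu$ can be approximated in both senses at once.

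\textbf{(b)} For Schwartz data, Deift and Zhou \cite{dz} obtained much finer asymptotics than Corollary \ref{cor:ss} and identified the profile as a solution of the second Painlev\'e equation. The corollary requires no smoothness and no moments.

\textbf{(c)} The proofs use both the defocusing sign and the fact that $u$ is real. The focusing and the complex equations are not treated here.
\end{remark}

\section{Proof of Theorem \ref{thm:1}}\label{sec:proof}

We begin by recalling the scattering data. For real $a\in L^1(\R)$ and $\im\xi\ge0$, let $p$ and $q$ be the bounded solutions of
\begin{equation}\label{pq}
p(x,\xi)=1+\int_x^\infty a(y)q(y,\xi)\ud y,\qquad q(x,\xi)=\int_x^\infty\e^{i\xi(y-x)}a(y)p(y,\xi)\ud y .
\end{equation}
Thus $p'=-aq$ and $q'=-i\xi q-ap$, primes denoting derivatives in $x$. Iteration of \eqref{pq} shows that $|p|\le\cosh\|a\|_1$ and $|q|\le\sinh\|a\|_1$. It also shows that both functions are continuous in $\xi$ and holomorphic for $\im\xi>0$, and that replacing $\xi$ by $-\bar\xi$ conjugates them. Since
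\begin{equation}\label{flux}
(|p|^2-|q|^2)'=-2(\im\xi)|q|^2,
\end{equation}
we have $|p|^2-|q|^2\ge1$, with equality for real $\xi$. Put
\[
A(\xi)\coloneqq\lim_{x\to-\infty}p(x,\xi),\quad \im\xi\ge0,\qquad\qquad B(\xi)\coloneqq\lim_{x\to-\infty}\e^{i\xi x}q(x,\xi),\quad\xi\in\R .
\]
Then $|A|\ge1$, and $|A|^2-|B|^2=1$ on $\R$. Hence the \emph{reflection coefficient} $r=r[a]\coloneqq\bar B/A$ satisfies
\begin{equation}\label{rbound}
r(-\xi)=\overline{r(\xi)},\qquad|r(\xi)|\le\tanh\|a\|_1,\qquad\xi\in\R .
\end{equation}
Our normalization is such that $r[a]=\hat a$ to first order in $a$. It is classical \cite{akns,dz} that every Schwartz solution obeys
\begin{equation}\label{evol}
r[u(t)](\xi)=\e^{it\xi^3}r[u(0)](\xi).
\end{equation}

We shall twice use the following principle, on which \cite{bp} also rests.
\begin{itemize}
\item[($\star$)] If maps $T_n$ of a Banach space have a common contraction constant $\theta<1$ and converge pointwise to $T$, then their fixed points $h_n$ converge to the fixed point $h$ of $T$.
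\end{itemize}
Indeed, $\|h_n-h\|\le(1-\theta)^{-1}\|T_nh-Th\|$.

\subsection{Convergence of reflection coefficients}

Our first step adapts \cite[Section~3.1]{bp}.

\begin{proposition}\label{prop:direct}
For each $\nu\in\mc M$ there is a function $r_\nu$ such that $r[a_n]\to r_\nu$ pointwise whenever $a_n\in L^1(\R)$ and $a_n\Rightarrow\nu$.
\end{proposition}

\begin{proof}
Fix $\xi\in\R$. It suffices to prove that the numbers $A_n(\xi)$ and $B_n(\xi)$ belonging to $a_n$ converge. Interlacing two sequences then shows that the limits depend only on $\nu$.

Suppose first that all $a_n$ vanish outside $[-L,L]$, and let $U_n(x)=\int_x^\infty a_n$. These functions and their variations are bounded by the constant $M$ of \eqref{tight}, and they converge as distributions. By Helly's theorem they converge in $L^1(-L,L)$. Also, $U_n(-L)\to\nu(\R)$. The functions
\[
h_\pm\coloneqq\e^{i\xi x/2\mp U_n}(p\pm q)
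\]
satisfy $h_\pm'=\frac{i\xi}2\e^{\mp2U_n}h_\mp$; in particular, $h_-$ solves \eqref{sl} with $a=a_n$ and $\lambda=-\xi^2/8$. So the pair $(h_+,h_-)$ is a fixed point of the map
\[
(T_nh)_\pm(x)=\e^{i\xi L/2}-\frac{i\xi}2\int_x^L\e^{\mp2U_n(y)}h_\mp(y)\ud y
\]
of $C([-L,L];\mathbb C^2)$. In the Bielecki norm $\max_{\pm,x}\e^{-\omega(L-x)}|h_\pm(x)|$, this map has Lipschitz constant at most $|\xi|\e^{2M}/(2\omega)$, which is less than $1$ for large $\omega$. The maps $T_n$ converge pointwise. By ($\star$) the values $h_\pm(-L)$ converge, and hence so do $A_n(\xi)$ and $B_n(\xi)$.

In general, Gronwall's inequality applied to \eqref{pq} shows that $A(\xi)$ and $B(\xi)$ are Lipschitz functions of $a$, with constant $\e^{2M}$, on the ball $\|a\|_1\le M$. Let $\chi$ be a continuous, compactly supported cutoff with values in $[0,1]$. The first part applies to $\chi a_n\Rightarrow\chi\nu$, and by \eqref{tight} we can make $\sup_n\|a_n-\chi a_n\|_1$ as small as we please. Therefore $A_n(\xi)$ and $B_n(\xi)$ are Cauchy sequences.
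\end{proof}

For the family \eqref{aeps} we have $r[a_\eps](\xi)=r[a](\eps\xi)$, while solving \eqref{pq} at $\xi=0$ gives $r[a](0)=\tanh\alpha$. Thus $r_{\alpha\delta_0}$ is identically equal to Portenko's parameter $\tanh\alpha$.

\subsection{Convergence of drifts}

We now go in the opposite direction. Fix $\rho\in(0,1)$ and let
\[
E\coloneqq-\ln(1-\rho^2).
\]
The estimates below depend on a drift $a\in\mc S$ only through the condition $|r[a]|\le\rho$. This condition is preserved by \eqref{evol}.

For $\ka>0$, the functions $p_\ka\coloneqq p(\cdot,i\ka)$ and $q_\ka\coloneqq q(\cdot,i\ka)$ are real, and $Z_\ka\coloneqq p_\ka^2-q_\ka^2\ge1$. By continuity $p_\ka$ is positive, and we may define $w_\ka=w_\ka[a]$ by
\[
p_\ka=\sqrt{Z_\ka}\cosh w_\ka,\qquad q_\ka=\sqrt{Z_\ka}\sinh w_\ka .
\]
Differentiating $q_\ka/p_\ka$ and using \eqref{flux}, we find
\begin{equation}\label{ric}
a=\tfrac\ka2\sinh2w_\ka-w_\ka',\qquad \ln Z_\ka(x)=2\ka\int_x^\infty\sinh^2w_\ka(y)\ud y .
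\end{equation}

\begin{proposition}\label{prop:inverse}
Let $a_n\in\mc S$ be such that $|r[a_n]|\le\rho$ and $r[a_n]\to r$ in $L^1_\loc$. Then $a_n$ converges in $H^s$ for every $s<-\frac12$, and $\sinh w_\ka[a_n]$ converges in $L^2(\R)$ for every $\ka>0$. The limits depend only on $r$.
\end{proposition}

We denote the limit of $a_n$ by $\mc I(r)$. The proof rests on two lemmas, the first of which expresses $Z_\ka$ and $w_\ka$ through the reflection coefficient.

Let $R$ be the Fourier multiplier on $L^2(\R)$ with symbol $r=r[a]$. By \eqref{rbound}, it maps real functions to real functions. Let $P$ and $Q_x$ be the operators of multiplication by $1_{(-\infty,0)}$ and $1_{(x,\infty)}$, and let
\[
\Gamma_x\coloneqq Q_xRP,\qquad e_\ka(y)\coloneqq\sqrt{2\ka}\,\e^{\ka y}1_{(-\infty,0)}(y).
\]
Since $\|\Gamma_x\|\le\rho$ and $\|e_\ka\|_2=1$, the map
\begin{equation}\label{fix}
\phi\longmapsto e_\ka+\Gamma_x^*\Gamma_x\phi
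\end{equation}
is a contraction with constant $\rho^2$. Its fixed point $\phi_{\ka,x}$ is real and has norm at most $(1-\rho^2)^{-1}$.

\begin{lemma}\label{lem:hankel}
Let $a\in\mc S$ and $|r[a]|\le\rho$. For $x\in\R$ and distinct $\ka,\mu>0$,
\begin{align}
\langle\phi_{\ka,x},e_\ka\rangle&=Z_\ka(x),\label{Z}\\
\int_x^\infty\e^{-\mu(y-x)}(R\phi_{\ka,x})(y)\ud y&=\sqrt{2\ka Z_\ka(x)Z_\mu(x)}\;\frac{\sinh(w_\ka(x)-w_\mu(x))}{\mu-\ka}.\label{diff}
\end{align}
\end{lemma}

\begin{proof}
Let $\tilde p,\tilde q$ solve $\tilde p'=a\tilde q$, $\tilde q'=i\xi\tilde q+a\tilde p$ and tend to $1$ and $0$, respectively, as $x\to-\infty$. They satisfy Volterra equations analogous to \eqref{pq}, and so share the boundedness, analyticity and symmetry of $p$ and $q$. We have
\begin{equation}\label{wr}
p\tilde p+q\tilde q=A,\qquad\im\xi\ge0,
\end{equation}
because the left-hand side does not depend on $x$. For real $\xi$, moreover,
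\begin{equation}\label{jump}
\tilde p/A=\bar p-r\e^{i\xi x}q,\qquad\tilde q/A=r\e^{i\xi x}p-\bar q,
\end{equation}
since both sides solve the same system and have the same limits at $-\infty$.

Let $\mc H_+$ and $\mc H_-$ be the Hardy spaces $H^2$ of the upper and lower half-planes. They consist of the Fourier transforms of $L^2$ functions supported in $(-\infty,0]$ and $[0,\infty)$, respectively. Fix $x$, omit it from the arguments, and define $\phi=P\phi$ by
\[
\hat\phi=(p_\ka p-q_\ka q)\,\hat e_\ka\in\mc H_+,\qquad\text{where }\ \hat e_\ka(\xi)=\frac{\sqrt{2\ka}}{\ka-i\xi}.
\]
We claim that $\phi=\phi_{\ka,x}$. By \eqref{jump},
\[
r\e^{i\xi x}\hat\phi=(p_\ka\bar q-q_\ka\bar p)\,\hat e_\ka+\frac{p_\ka\tilde q+q_\ka\tilde p}{A}\,\hat e_\ka .
\]
The second term belongs to $\mc H_+$, as $|A|\ge1$. The first belongs to $\mc H_-$, because $p_\ka q(-\xi)-q_\ka p(-\xi)$ vanishes at the pole $\xi=-i\ka$ of $\hat e_\ka$. Hence $h\coloneqq(\Gamma_x\phi)(\cdot+x)$ has the Fourier transform
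\begin{equation}\label{hhat}
\hat h(\xi)=\big(p_\ka q(-\xi)-q_\ka p(-\xi)\big)\hat e_\ka(\xi).
\end{equation}
The complex conjugates of \eqref{jump} now show that the Fourier transform of $R^*\Gamma_x\phi$ is
\[
\bar r\e^{-i\xi x}\hat h=\hat\phi-m(-\xi)\hat e_\ka,\qquad\text{where }\ m\coloneqq(p_\ka\tilde p+q_\ka\tilde q)/A .
\]
By \eqref{wr} we have $m(i\ka)=1$, so that $(m(-\xi)-1)\hat e_\ka\in\mc H_-$. Applying $P$ we obtain $\Gamma_x^*\Gamma_x\phi=\phi-e_\ka$, which is the claim.

Finally, $\langle\phi,e_\ka\rangle=\sqrt{2\ka}\,\hat\phi(i\ka)=Z_\ka$. The left-hand side of \eqref{diff} is $\hat h(-i\mu)$, and by \eqref{hhat} this equals $\sqrt{2\ka}\,(p_\ka q_\mu-q_\ka p_\mu)/(\ka-\mu)$, as required.
\end{proof}

The second lemma collects scale-invariant bounds.

\begin{lemma}\label{lem:apriori}
Let $a\in\mc S$, $|r[a]|\le\rho$ and $\ka>0$. Then, with an absolute constant $C$,
\begin{align}
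2\ka\int_\R\sinh^2w_\ka\ud x=\ka\int_\R(\cosh2w_\ka-1)\ud x&\le E,\label{entropy}\\
\frac1\ka\int_{-\ka}^\ka|\hat a(\xi)|^2\ud\xi&\le C(E+E^2).\label{besov}
\end{align}
Also, there are $\gamma,C_\rho>0$ depending only on $\rho$ such that, for all intervals $I$ of length $1/\ka$,
\begin{equation}\label{rh}
\ka\int_I\e^{(2+\gamma)|w_\ka|}\ud x\le C_\rho .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Z} we have $Z_\ka\le(1-\rho^2)^{-1}$, so \eqref{entropy} follows from \eqref{ric}. Next, write
\begin{equation}\label{split}
a=\ka\sinh w_\ka-w_\ka'+\ka(\cosh w_\ka-1)\sinh w_\ka .
\end{equation}
Both $|w_\ka|$ and $\cosh w_\ka-1$ are bounded by $|\sinh w_\ka|$. Hence the Fourier transforms of the first two terms have norms at most $C\sqrt{\ka E}$ in $L^2(-\ka,\ka)$, while the third term has $L^1$ norm at most $E/2$. This proves \eqref{besov}.

For \eqref{rh}, we check that $\e^{2w_\ka}$ is a Muckenhoupt $A_2$ weight. Let $I$ be any interval and $\mu=1/|I|$. If $\mu\le\ka$, then by \eqref{entropy} the averages of $\e^{\pm2w_\ka}$ over $I$ are at most $2(1+E)$. If $\mu>\ka$, the same bound holds for $\e^{\pm2w_\mu}$, and by \eqref{ric} and \eqref{entropy}
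\[
\int_I|(w_\ka-w_\mu)'|\ud x\le\frac\ka2\int_I\cosh2w_\ka\ud x+\frac\mu2\int_I\cosh2w_\mu\ud x\le1+E .
\]
In either case the product of the averages of $\e^{2w_\ka}$ and $\e^{-2w_\ka}$ over $I$ is at most $4(1+E)^2\e^{2(1+E)}$. The reverse H\"older inequality \cite{cf} says that an $A_2$ weight $\omega$ satisfies
\[
\frac1{|I|}\int_I\omega^{1+\gamma/2}\le C\Big(\frac1{|I|}\int_I\omega\Big)^{1+\gamma/2}
\]
on all intervals, with $\gamma,C>0$ depending only on its $A_2$ constant. Taking $\omega=\e^{\pm2w_\ka}$ and $|I|=1/\ka$ gives \eqref{rh}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:inverse}]
We mark the objects belonging to $a_n$ by a superscript $n$. For the limit $r$, we define $\phi_{\ka,x}$ by \eqref{fix} and $Z_\ka$ by \eqref{Z}. These definitions make sense for $x\in[-\infty,\infty]$. Since $Q_x$ is strongly continuous on this compact interval, ($\star$) shows that $Z_\ka$ and $Z^n_\ka$ are continuous there. They equal $1$ at $+\infty$.

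The multipliers $R^n$ and their adjoints converge strongly. Hence, by ($\star$) again,
\[
\phi^n_{\ka,x}\to\phi_{\ka,x}\quad\text{and}\quad Z^n_\ka(x)\to Z_\ka(x),\qquad x\in[-\infty,\infty].
\]
By \eqref{diff}, $w^n_\ka-w^n_\mu$ converges pointwise for each $\mu\ne\ka$. As $\|w_\mu^n\|_2^2\le E/(2\mu)$ and $\mu$ may be arbitrarily large, $w_\ka^n$ converges in measure on bounded intervals.

The functions $\sinh^2w^n_\ka$ are uniformly integrable on bounded intervals by \eqref{rh}. Furthermore, by \eqref{ric},
\[
\lim_{n\to\infty}2\ka\int_{|x|>L}\sinh^2w^n_\ka\ud x=\ln Z_\ka(L)+\ln Z_\ka(-\infty)-\ln Z_\ka(-L),
\]
and this tends to $0$ as $L\to\infty$. Vitali's theorem now shows that $\sinh w^n_\ka$ converges in $L^2(\R)$.

The functions $w^n_\ka$ and $\cosh w^n_\ka-1$ are Lipschitz functions of $\sinh w_\ka^n$ that vanish at zero, so they converge in $L^2(\R)$ too. By \eqref{split}, $a_n$ converges in $H^{-1}$. By \eqref{besov}, it is bounded in $H^s$ for every $s<-\frac12$, and interpolation gives convergence in all these spaces. Interlacing two sequences shows that the limits depend only on $r$.
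\end{proof}

\subsection{Convergence of solutions}

It remains to insert the time evolution.

\begin{corollary}\label{cor:time}
Let $u_n$ be Schwartz solutions such that $|r[u_n(0)]|\le\rho$ and $r[u_n(0)]\to r$ in $L^1_\loc$. Then, locally uniformly in $t$, we have $u_n(t)\to\mc I(\e^{it\xi^3}r)$ in $H^s$ for $s<-\frac12$, and $\sinh w_\ka[u_n(t)]$ converges in $L^2(\R)$ for $\ka>0$.
\end{corollary}

\begin{proof}
If $t_n\to t$, then $r[u_n(t_n)]\to\e^{it\xi^3}r$ in $L^1_\loc$ by \eqref{evol}. So Proposition \ref{prop:inverse} applies to $u_n(t_n)$, and the limits depend only on $t$. The same is true along any subsequence of the $u_n$. For continuous functions of $t$, this property is equivalent to locally uniform convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Let $u_n(0)\Rightarrow\nu$. By \eqref{tight}, \eqref{rbound} and Proposition \ref{prop:direct}, Corollary \ref{cor:time} applies with $r=r_\nu$. Thus $u_n$ converges to
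\begin{equation}\label{formula}
u_\nu(t)\coloneqq\mc I(\e^{it\xi^3}r_\nu).
\end{equation}
Uniqueness and (a) are immediate. For (c), we may take $\|u_n(0)\|_1\le\|\nu\|$ and $\rho=\tanh\|\nu\|$. Then $E=2\ln\cosh\|\nu\|\le\min(\|\nu\|^2,2\|\nu\|)$, and we pass to the limit in \eqref{besov}.

For (b), fix $T$ and $s$. Restrict $\nu_n$ to an interval containing $[-n,n]$ and mollify it at a scale at most $1/n$, so as to obtain $a_n\in\mc S$ whose solution is within $1/n$ of $u_{\nu_n}$ in $C([-T,T];H^s)$. This is possible by what we have just proved. By \eqref{tight} we have $a_n\Rightarrow\nu$, so these Schwartz solutions converge to $u_\nu$. Hence so does $u_{\nu_n}$.
\end{proof}

\section{The limit as a distributional solution}\label{sec:weak}

Convergence in $H^s$ with $s<-\frac12$ gives no information about the nonlinear term in \eqref{mkdv}. Our second main result supplies it.

\begin{thm}\label{thm:2}
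For each $\nu\in\mc M$, $u_\nu$ belongs to $L^3_\loc(\R^2)$ and satisfies
\[
\partial_tu_\nu+\partial_x^3u_\nu=2\partial_x(u_\nu^3)
\]
in the sense of distributions on $\R^2$. If $\nu_n\Rightarrow\nu$, then $u_{\nu_n}\to u_\nu$ in $L^3_\loc(\R^2)$.
\end{thm}

Throughout this section, $u$ is a Schwartz solution with $|r[u(0)]|\le\rho$, and $w_\ka(t,x)\coloneqq w_\ka[u(t)](x)$. The theorem will be deduced from the following estimate.

\begin{proposition}\label{prop:level}
For each compact $K\subset\R^2$ there are $C,c>0$, depending only on $K$ and $\rho$, such that
\[
|\{(t,x)\in K:|u(t,x)|>\Lambda\}|\le C\Lambda^{-3}\e^{-c\sqrt{\ln\Lambda}},\qquad\Lambda\ge2 .
\]
\end{proposition}

To prove it, we estimate separately the two terms in $u=\frac\ka2\sinh2w_\ka-\partial_xw_\ka$, for $\ka$ slightly larger than $\Lambda$.

\subsection{Local smoothing}

\begin{lemma}\label{lem:kato}
For each compact $K\subset\R^2$ there is a constant $C_K$ such that
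\[
\iint_K(\partial_xw_\ka)^2\ud x\ud t\le C_KE/\ka,\qquad\ka>0 .
\]
\end{lemma}

\begin{proof}
Write $w=w_\ka$, $\mathsf C=\cosh2w$ and $\mathsf S=\sinh2w$. From \eqref{pq}, differentiated in $t$, and from \eqref{ric}, we see that $w$ is smooth. We also see that, locally uniformly in $t$, the functions $w$, $w_t$ and all $x$-derivatives of $w$ are bounded, and that $w$ and its $x$-derivatives tend to $0$ as $x\to+\infty$.

Substitute $u=\frac\ka2\mathsf S-w_x$ in \eqref{mkdv} and use $\mathsf S_{xxx}=2\mathsf Cw_{xxx}+12\mathsf Sw_xw_{xx}+8\mathsf Cw_x^3$. This gives
\[
0=u_t+u_{xxx}-2(u^3)_x=(\ka\mathsf C-\partial_x)\mc G,\qquad\mc G\coloneqq w_t+w_{xxx}-2w_x^3-\tfrac32\ka^2\mathsf S^2w_x .
\]
Since $\mathsf C\ge1$ and $\mc G$ is bounded in $x$, we must have $\mc G=0$. (This is the equation of Calogero, Degasperis and Fokas \cite{cd,fokas}.) Multiplying by $2\mathsf S$ and using $\mathsf C_{xxx}=2\mathsf Sw_{xxx}+12\mathsf Cw_xw_{xx}+8\mathsf Sw_x^3$, we obtain
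\[
\mathsf C_t+\mathsf C_{xxx}=\partial_x\Big[6\mathsf Cw_x^2+\tfrac12\ka^2(\mathsf C-1)^2(\mathsf C+2)\Big].
\]
The expression in brackets is at least $6w_x^2$.

Let $K\subset[-T,T]^2$. Choose a smooth $\chi$ increasing from $0$ to $1$, with $\chi'$ compactly supported and positive on $[-T,T]$. Integrating the last identity against $\chi$ yields
\[
6\int_{-T}^T\!\int_\R\chi'w_x^2\ud x\ud t\le\int_\R(\mathsf C(-T,x)-1)\ud x+\int_{-T}^T\!\int_\R|\chi'''|(\mathsf C-1)\ud x\ud t .
\]
By \eqref{entropy}, the right-hand side is at most $(1+2T\|\chi'''\|_\infty)E/\ka$.
\end{proof}

\subsection{Half-line projections along the Airy flow}

This subsection concerns linear equations only, and its constants are absolute. Let $W(t)=\e^{-t\partial_x^3}$ be the Airy group; its symbol is $\e^{it\xi^3}$. For $z=(t,x)\in\R^2$, let
\[
\Pi_z\coloneqq W(-t)Q_xW(t).
\]
We are going to show that, for a fixed $f$, the set of all $\Pi_zf$ can be covered by few balls. We first need a fact about the Schr\"odinger group.

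\begin{lemma}\label{lem:var}
Let $g\in L^2(\R)$ and $G(\tau)=\e^{-i\tau\partial_x^2}Q_0\e^{i\tau\partial_x^2}g$. For any monotone sequence $\tau_0,\dots,\tau_N$,
\[
\sum_{j=1}^N\|G(\tau_j)-G(\tau_{j-1})\|_2^4\le C\|g\|_2^4 .
\]
\end{lemma}

\begin{proof}
We may assume that the sequence is strictly increasing; let $I_j=(\tau_{j-1},\tau_j)$. For an interval $I$ put
\[
[b]_I^2\coloneqq\int_I\int_I\frac{|b(\tau)-b(\tau')|^2}{|\tau-\tau'|^{3/2}}\ud\tau\ud\tau' .
\]
Up to a constant factor, $[b]_\R$ is the norm of $\dot H^{1/4}(\R)$, and $\|b\|_4\le C[b]_\R$ by Sobolev's inequality. Extension by zero is bounded from $H^{1/4}(0,1)$ to $H^{1/4}(\R)$ \cite[Ch.~1, Thm.~11.4]{lm}. By scaling and H\"older's inequality, for any bounded interval $I$,
\begin{equation}\label{ext}
[1_Ib]_\R^2\le C\big([b]_I^2+\|b\|_{L^4(I)}^2\big).
\end{equation}
Since the $I_j$ are disjoint, it follows that
\begin{equation}\label{two}
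\sum_j[1_{I_j}b]_\R^4\le C[b]_\R^4,\qquad\Big[\sum_j1_{I_j}b_j\Big]_\R^2\le2\sum_j[1_{I_j}b_j]_\R^2\le C\sum_j[b_j]_\R^2 .
\end{equation}
For the middle inequality, note that at most two indices $j$ contribute at each pair $(\tau,\tau')$.

Let $\mc D$ be the dense set of $g\in L^2(\R)$ with $\hat g\in C_c^\infty(\R\setminus\{0\})$. For $g\in\mc D$, let $g^0(\tau)$ and $g^1(\tau)$ be the values at $x=0$ of $\e^{i\tau\partial_x^2}g$ and of its $x$-derivative. The substitution $\sigma=\xi^2$ and Plancherel's theorem give
\[
\|g^0\|_{\dot H^{1/4}}+\|g^1\|_{\dot H^{-1/4}}\le C\|g\|_2 .
\]
Let $g\in\mc D$, and let $h_j\in\mc D$ be unit vectors. Integration by parts on $(0,\infty)$ shows that
\[
\langle G(\tau_j)-G(\tau_{j-1}),h_j\rangle=i\int_{I_j}g^0\,\overline{h_j^1}\ud\tau-i\int_{I_j}g^1\,\overline{h_j^0}\ud\tau\eqqcolon X_j+Y_j .
\]
We have $|X_j|\le C[1_{I_j}g^0]_\R$, so $\sum|X_j|^4\le C\|g\|_2^4$ by the first part of \eqref{two}. By its second part, for any scalars $c_j$,
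\[
\Big|\sum_j\bar c_jY_j\Big|\le C\|g^1\|_{\dot H^{-1/4}}\Big[\sum_jc_j1_{I_j}h_j^0\Big]_\R\le C\|g\|_2\Big(\sum_j|c_j|^2\Big)^{1/2}.
\]
Thus $\sum|Y_j|^4\le(\sum|Y_j|^2)^2\le C\|g\|_2^4$. Taking the supremum over the $h_j$ and using the density of $\mc D$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:net}
Let $f\in L^2(\R)$ be real and let $\delta\in(0,1)$. There is a set $\mc N(f)\subset\R^2$ of at most $C\delta^{-22}$ points such that
\[
\min_{z'\in\mc N(f)}\|\Pi_zf-\Pi_{z'}f\|_2\le\delta\|f\|_2,\qquad z\in\R^2 .
\]
\end{lemma}

\begin{proof}
Assume that $\|f\|_2=1$. Let $f_t=W(t)f$, which is real, and let $F_t(x)=\int_{-\infty}^xf_t^2$.

\smallskip\noindent\emph{Step 1. A two-particle operator.} Define
\[
V_t\coloneqq W(-t)\widetilde V_tW(t),\qquad(\widetilde V_tg)(x)\coloneqq f_t(x)\int_{-\infty}^xf_t(y)g(y)\ud y .
\]
We claim that, for $t_0<\dots<t_N$,
\begin{equation}\label{Vvar}
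\sum_j\|V_{t_j}-V_{t_{j-1}}\|^4\le C .
\end{equation}
Since $W(t)$ is real and unitary, the integral kernel of $V_t$ is
\[
\e^{t(\partial_x^3+\partial_y^3)}\,1_{\{x>y\}}\,\e^{-t(\partial_x^3+\partial_y^3)}(f\otimes f).
\]
In the variables $X=x-y$ and $Y=(x+y)/2$ we have $\partial_x^3+\partial_y^3=3\partial_X^2\partial_Y+\frac14\partial_Y^3$. Apply the unitary Fourier transform in $Y$, with dual variable $\eta$, and let $g_\eta(X)$ be the transform of $f\otimes f$. The kernel becomes $G_\eta(-3\eta t)$, where $G_\eta$ is built from $g_\eta$ as in Lemma \ref{lem:var}. We bound the operator norm by the Hilbert--Schmidt norm and use Minkowski's inequality:
\begin{align*}
\Big(\sum_j\|V_{t_j}-V_{t_{j-1}}\|^4\Big)^{1/2}&\le\int_\R\Big(\sum_j\|G_\eta(-3\eta t_j)-G_\eta(-3\eta t_{j-1})\|_2^4\Big)^{1/2}\ud\eta\\
&\le C\int_\R\|g_\eta\|_2^2\ud\eta=C .
\end{align*}

\smallskip\noindent\emph{Step 2. Recovering the projections from $V_t$.} The function $F_t$ carries the measure $f_t^2\ud x$ to Lebesgue measure on $(0,1)$. Hence
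\[
J_th\coloneqq W(-t)\big(f_t\cdot(h\circ F_t)\big)
\]
defines an isometry of $L^2(0,1)$ into $L^2(\R)$, and
\begin{equation}\label{PiJ}
\Pi_{(t,x)}f=J_t1_{(F_t(x),1)} .
\end{equation}
Let $h_\omega(\sigma)=\e^{i\omega\sigma}$ for $\omega\in\R$. Direct integration gives $(I-i\omega V_t)J_th_\omega=f$ for every $t$. Therefore
\[
(I-i\omega V_t)(J_t-J_{t'})h_\omega=i\omega(V_t-V_{t'})J_{t'}h_\omega .
\]
The operator $I-i\omega\widetilde V_t$ has the inverse
\[
g\longmapsto g+i\omega f_t(x)\int_{-\infty}^x\e^{i\omega(F_t(x)-F_t(y))}f_t(y)g(y)\ud y,
\]
whose norm is at most $1+|\omega|$. It follows that
\[
\|(J_t-J_{t'})h_\omega\|_2\le|\omega|(1+|\omega|)\|V_t-V_{t'}\| .
\]
Now expand $1_{(\sigma,1)}$ in the basis $h_{2\pi k}$, $k\in\mathbb Z$. For $k\ne0$ the coefficients are at most $1/(\pi|k|)$ in modulus. Treating $|k|\le N$ and $|k|>N$ separately, we get
\begin{equation}\label{JJ}
\|(J_t-J_{t'})1_{(\sigma,1)}\|_2\le CN^2\|V_t-V_{t'}\|+2N^{-1/2},\qquad\sigma\in[0,1],\ N\ge1 .
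\end{equation}

\smallskip\noindent\emph{Step 3. Counting.} Take $N=\lceil64\delta^{-2}\rceil$. For a small absolute constant $c$, the right-hand side of \eqref{JJ} is at most $\delta/2$ whenever $\|V_t-V_{t'}\|\le c\delta^5$. By \eqref{Vvar}, a set of times whose operators $V_t$ are pairwise more than $c\delta^5$ apart has at most $C\delta^{-20}$ elements. Choose a maximal such set. For each time $t'$ in it, choose $C\delta^{-2}$ points $x'$ so that every number in $[0,1]$ is within $\delta^2/4$ of one of the values $F_{t'}(x')$. Since $J_{t'}$ is an isometry, \eqref{PiJ} and \eqref{JJ} show that the points $(t',x')$ form the required set.
\end{proof}

\subsection{Proof of Theorem \ref{thm:2}}

We now apply Lemma \ref{lem:net} to the contractions \eqref{fix}.

\begin{lemma}\label{lem:wlevel}
There is a constant $C_1$, depending only on $\rho$, such that
\[
|\{z\in\R^2:|w_\ka(z)|>\eps\}|\le\ka^{-4}\exp(C_1\ln^2\eps),\qquad\ka>0,\quad0<\eps\le\tfrac12 .
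\]
\end{lemma}

\begin{proof}
Constants in this proof depend only on $\rho$. Let $R$ be the multiplier with symbol $r[u(0)]$. By \eqref{evol}, the multiplier belonging to $u(t)$ is $W(t)R$. So for $\ka=1$ and $z=(t,x)$ the map \eqref{fix} takes the form
\[
\Theta_z\phi=e_1+PR^*\Pi_zRP\phi .
\]
Let $\phi_z$ be its fixed point. All the maps $\Theta_z$ preserve the ball of radius $D\coloneqq(1-\rho^2)^{-1}$ in real $L^2(\R)$.

Let $\delta=\eps/(4D^2)$. Using Lemma \ref{lem:net}, define finite subsets of this ball by
\[
\mc E_0=\{0\},\qquad\mc E_{n+1}=\{\Theta_{z'}\phi:\ \phi\in\mc E_n,\ z'\in\mc N(RP\phi)\}.
\]
Given $z\in\R^2$ and $\phi\in\mc E_n$, a suitable $z'\in\mc N(RP\phi)$ satisfies
\[
\|\phi_z-\Theta_{z'}\phi\|_2\le\|\Theta_z\phi_z-\Theta_z\phi\|_2+\|\Theta_z\phi-\Theta_{z'}\phi\|_2\le\rho^2\|\phi_z-\phi\|_2+\delta D .
\]
By induction, the distance from $\phi_z$ to $\mc E_n$ is at most $\rho^{2n}D+\delta D^2$. Hence, for some $n\le C|\ln\eps|$, every $\phi_z$ is within $\eps/2$ of $\mc E_n$. This set has at most $(C\delta^{-22})^n\le\exp(C\ln^2\eps)$ elements.

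Next, consider the linear operator
\[
(\mc T\phi)(t,x)\coloneqq\int_x^\infty\e^{-2(y-x)}(W(t)R\phi)(y)\ud y .
\]
Clearly $|\mc T\phi|\le\|\phi\|_2$. The Strichartz estimate $\|W(t)f\|_{L^8(\R^2)}\le C\|f\|_2$ (see \cite{kpv91}) gives $\|\mc T\phi\|_{L^8(\R^2)}\le C\|\phi\|_2$. Since $Z_1,Z_2\ge1$, formula \eqref{diff} shows that
\[
|w_1(z)-w_2(z)|\le|(\mc T\phi_z)(z)| .
\]
So if $|w_1(z)-w_2(z)|>\eps$, then $|(\mc T\phi)(z)|>\eps/2$ for some $\phi\in\mc E_n$. For each $\phi$, this happens on a set of measure at most $C\eps^{-8}$. We have proved the case $\ka=1$ of the estimate
\begin{equation}\label{dyadic}
|\{|w_\ka-w_{2\ka}|>\eps\}|\le\ka^{-4}\exp(C\ln^2\eps).
\end{equation}
The general case follows by applying this one to the solution $\ka^{-1}u(\ka^{-3}t,\ka^{-1}x)$. Indeed, its reflection coefficient is bounded by $\rho$, and its functions $w_\mu$ are $w_{\ka\mu}(\ka^{-3}t,\ka^{-1}x)$.

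Finally, \eqref{pq} shows that $w_\mu\to0$ pointwise as $\mu\to\infty$. Thus $w_\ka=\sum_{j\ge0}(w_{2^j\ka}-w_{2^{j+1}\ka})$. If $|w_\ka|>\eps$, then for some $j$ the $j$th term exceeds $\eps/(2(j+1)^2)$ in modulus. By \eqref{dyadic},
\[
|\{|w_\ka|>\eps\}|\le\ka^{-4}\exp(2C\ln^2\eps)\sum_{j\ge0}16^{-j}\exp\big(2C\ln^2(2(j+1)^2)\big),
\]
and the series converges.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:level}]
Let $0<\eps\le\frac12$ and $\ka=\Lambda/(4\eps)$. Where $|w_\ka|\le\eps$ we have $\frac\ka2|\sinh2w_\ka|\le2\ka\eps=\Lambda/2$. So, by \eqref{ric}, $|u|>\Lambda$ implies that $|\partial_xw_\ka|>\Lambda/2$ or $|w_\ka|>\eps$. Lemmas \ref{lem:kato} and \ref{lem:wlevel} give
\[
|\{z\in K:|u(z)|>\Lambda\}|\le C\eps\Lambda^{-3}+16\Lambda^{-4}\exp(C_1\ln^2\eps).
\]
For large $\Lambda$ take $\eps=\e^{-c\sqrt{\ln\Lambda}}$ with $c=(2C_1)^{-1/2}$. The last term then equals $16\Lambda^{-7/2}$, and the estimate follows. For bounded $\Lambda$ it is trivial.
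\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Let $u_n$ be any Schwartz solutions as in Corollary \ref{cor:time}, and let $K\subset\R^2$ be compact. In the formula
\[
u_n=\tfrac\ka2\sinh2w^n_\ka-\partial_xw^n_\ka,
\]
the first term converges in $L^1(K)$ by that corollary. The second is $O(\ka^{-1/2})$ in $L^2(K)$, uniformly in $n$, by Lemma \ref{lem:kato}. As $\ka$ is arbitrary, $u_n$ is a Cauchy sequence in $L^1(K)$.

Since $\int_2^\infty\Lambda^{-1}\e^{-c\sqrt{\ln\Lambda}}\ud\Lambda<\infty$, Proposition \ref{prop:level} shows that the functions $|u_n|^3$ are uniformly integrable on $K$. Hence $u_n$ converges in $L^3_\loc(\R^2)$. The limit is the distribution $\mc I(\e^{it\xi^3}r)$, and we may pass to the limit in the equation. Choosing $u_n(0)\Rightarrow\nu$ proves the first assertion.

The second follows as part (b) of Theorem \ref{thm:1} did, with $L^3(K)$ in place of $C([-T,T];H^s)$.
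\end{proof}

\section{A version for bounded reflection coefficients}\label{sec:flow}

Theorem \ref{thm:1} does not assert that $u_\nu(t)$ is a finite measure; this is false already for the Airy equation. To obtain a group we enlarge the class of data.

Let $\mc R$ be the set of $r\in L^\infty(\R)$ such that $r(-\xi)=\overline{r(\xi)}$ and $\|r\|_\infty<1$. By the classical inverse scattering theorem \cite{bc,dz}, each Schwartz function in $\mc R$ equals $r[a]$ for some $a\in\mc S$. Using even cutoffs and mollifiers, we can approximate any $r\in\mc R$ in $L^1_\loc$ by such functions without increasing the supremum norm. Proposition \ref{prop:inverse} therefore defines $\mc I(r)$ for all $r\in\mc R$. Put
\[
\mc X\coloneqq\mc I(\mc R)\subset\bigcap_{s<-1/2}H^s .
\]
This class contains $\mc M$, because $\mc I(r_\nu)=\nu$. It is invariant under scaling, which acts on $\mc R$ by dilations.

\begin{thm}\label{thm:3}
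The map $\mc I\colon\mc R\to\mc X$ is a bijection, and the formula
\[
\Phi(t)\,\mc I(r)\coloneqq\mc I(\e^{it\xi^3}r),\qquad t\in\R,
\]
defines a group of transformations of $\mc X$. Each of its orbits is continuous in $H^s$ for $s<-\frac12$, belongs to $L^3_\loc(\R^2)$, and solves \eqref{mkdv} in the sense of distributions. For $\nu\in\mc M$ we have $\Phi(t)\nu=u_\nu(t)$.
\end{thm}

\begin{proof}
In view of Corollary \ref{cor:time}, formula \eqref{formula} and the proof of Theorem \ref{thm:2}, only the injectivity of $\mc I$ remains to be shown. Let $a=\mc I(r)$, and let $w_\ka$ and $Z_\ka$ be the limits found in the proof of Proposition \ref{prop:inverse}. Passing to the limit, we see that $\sinh w_\ka\in L^2(\R)$ and that \eqref{ric} holds, its first identity in the sense of distributions. Also, for almost every $x$, \eqref{diff} holds for all distinct rational $\ka,\mu>0$.

First, $a$ determines $w_\ka$. Indeed, let $w$ and $\tilde w$ both solve the first equation in \eqref{ric}, with $\sinh w,\sinh\tilde w\in L^2(\R)$. Then $d=w-\tilde w$ satisfies
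\[
d'=\ka\cosh(w+\tilde w)\sinh d\in L^1_\loc .
\]
So $d^2$ is nondecreasing and integrable, and $d=0$. By \eqref{ric}, $a$ determines $Z_\ka$ as well.

Next, the functions $e_\ka$ with rational $\ka$ span a dense subspace of $L^2(-\infty,0)$. Likewise, the functions $\e^{-\mu(\cdot-x)}$ with rational $\mu\ne\ka$ span a dense subspace of $L^2(x,\infty)$. Hence, by \eqref{diff}, for almost every $x$ the operator
\[
S_x\coloneqq\Gamma_x(I-\Gamma_x^*\Gamma_x)^{-1}
\]
is determined by $a$. We have $S_x^*S_x=\psi(\Gamma_x^*\Gamma_x)$, where $\psi(\sigma)=\sigma/(1-\sigma)^2$ is strictly increasing on $[0,1)$. So $a$ determines $\Gamma_x^*\Gamma_x$, and then $\Gamma_x=S_x(I-\Gamma_x^*\Gamma_x)$. Letting $x\to-\infty$ we recover $Re_1$. Since $\hat e_1$ has no zeros, this determines $r$.
\end{proof}

In particular, solutions that start from different measures never meet. Also, if $u_\nu(t_0)$ happens to be a finite measure $\nu'$, then $u_{\nu'}(t)=u_\nu(t_0+t)$ for all $t$.

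\end{document}
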